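\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Global stability for anisotropic systems of wave equations\\ with quadratic nonlinearities in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global stability of the trivial solution for a class of anisotropic systems of quasilinear wave equations in $2+1$ dimensions with quadratic nonlinearities. The light cones may cross, and the quadratic terms obey no algebraic null condition. Anderson proved stability for cubic interactions, which are critical with respect to decay. Quadratic interactions are supercritical by a factor of $t^{1/2}$. We also show that transversality of the cones is not enough at this order: a semilinear quadratic interaction can make the energy grow faster than every power of $t$. The proof of stability combines an energy estimate adapted to the crossing, trace estimates on the cones, and a decay estimate based on the scaling vector field.
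\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns small solutions of systems such as
\begin{equation}\label{eq:model}
\begin{aligned}
\Box\psi&=-\p_t^2\psi+\p_1^2\psi+\p_2^2\psi=(\p_t\phi)(\p_t^2\psi),\\
\Box'\phi&=-\p_t^2\phi+\lambda_1^{-2}\p_1^2\phi+\lambda_2^{-2}\p_2^2\phi=(\p_t\psi)(\p_t^2\phi)
\end{aligned}
\end{equation}
in $2+1$ dimensions. Each wave changes the speed of the other. When $\lambda_1<1<\lambda_2$, the light cones cross along four rays, so the waves never separate.

Motivated by crystal optics, Anderson \cite{And} studied this pair of operators with cubic semilinear terms and quartic quasilinear terms. He proved global stability when $\lambda_1,\lambda_2\ne1$ and every cubic term contains both waves. Free waves decay like $t^{-1/2}$, so a cubic nonlinearity misses integrability only by a logarithm, and Gronwall's inequality gives a slowly growing energy. For \eqref{eq:model} it gives only $e^{C\e\sqrt t}$, where $\e$ is the size of the data. The scalar equation $\Box\psi=(\p_t\psi)(\p_t^2\psi)$ does in fact blow up at times of order $\e^{-2}$ \cite{Ali99}. We prove that \eqref{eq:model} is nevertheless stable.

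\begin{theorem}[special case of the main theorem]
Let $\Delta_1,\dots,\Delta_m$ be the Laplacians of constant Riemannian metrics on $\R^2$, and consider
\[
\p_t^2u_I=c_I(\p u_1,\dots,\p u_m)^2\Delta_Iu_I,\qquad c_I(0)=1 .
\]
Suppose that the light cones are pairwise nowhere tangent and that no three share a ray. Suppose also that each scalar equation obtained by setting the other unknowns to zero satisfies the two null conditions of Alinhac \cite{AliI}. Then small, smooth, compactly supported data give global solutions, which scatter.
\end{theorem}

No condition is placed on how $c_I$ depends on the other waves. The general statement is Theorem~\ref{thm:main}, which also contains Anderson's system. The form of the quadratic terms matters: Proposition~\ref{prop:unstable} shows that the term $(\p_t\phi)(\p_t\psi)$ destroys stability when the cones cross.

Section~\ref{sec:decay} contains the linear decay estimate, Section~\ref{sec:example} the unstable example, and Section~\ref{sec:main} the main theorem and its proof.

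\subsection{Nonlinear waves in two dimensions and related results}

In $3+1$ dimensions, global existence under the null condition is due to Klainerman \cite{Kla86} and Christodoulou \cite{Chr}. In $2+1$ dimensions the analogous problem is the cubic one; see Katayama \cite{Kat} and the references there. The step from cubic to quadratic quasilinear terms was taken by Alinhac \cite{AliI}, who introduced the ghost weight for this purpose. He also proved blow up for generic data when either null condition fails \cite{Ali99,AliII}. Later work on a single cone includes \cite{CLM,Zha,Yu}.

Klainerman and Sideris \cite{KS} developed a vector field method without boosts for systems with several speeds. In two dimensions, such systems were treated by Hoshiga and Kubo \cite{HK} and Hidano \cite{Hid} in the cubic case, and by Hoshiga \cite{Hos} with quadratic null forms. These works use rotations, and their cones are disjoint.

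Less is known without rotations. Liess \cite{Lie} treated biaxial crystals with quartic nonlinearities. After \cite{And}, Wang \cite{Wang} studied a semilinear quadratic system in $3+1$ dimensions with tangent cones and a null structure. Klainerman and Wang \cite{KW} derived decay from the scaling vector field alone, and applied it to cubic semilinear systems in $3+1$ dimensions. In all of these problems the nonlinearity is at worst critical. We know of no earlier global result for quadratic nonlinearities in $2+1$ dimensions with crossing cones.

\subsection{Controlling a supercritical interaction}

Near a crossing ray, $\psi$ sees the front of $\phi$ as a perturbation of size $\e t^{-1/2}$ and unit width. Heuristically, this is a waveguide. It traps high frequencies, which then travel at the wrong speed. Low frequencies pass through almost unchanged, because $\p\phi$ has mean zero across the front. The proof has three ingredients.

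\begin{enumerate}
\item For high frequencies we multiply and commute with a timelike vector field tangent to the cone of the \emph{other} wave. Transversality is what provides such a field. The estimate loses a power of $t$, but the power does not depend on the number of derivatives. We also use Alinhac's ghost weight \cite{AliI}. Since the flat cones are far from null inside the waveguide, we attach it only to the scaling direction.
\item Commuting with the scaling vector field $S$ is done perturbatively, in the spirit of Kato's smooth operators \cite{Kato}. A free wave can stay within unit distance of another cone for a time $t^{1/2}$, which is exactly borderline. We gain a power of $t$ from the mean zero property and an estimate of Morawetz type \cite{Mor}. The resulting loss of derivatives is paid for by the first step.
\item Decay comes from integrating by parts in $S$ against the fundamental solution. This idea, and the interpolation scheme that goes with it, are from \cite{And}; see also \cite{KW}. We carry it out in hyperbolic coordinates, which were used for the wave equation in, for example, \cite{Tat}. The quadratic terms need one more gain, which comes from writing them as angular derivatives up to better terms.
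\end{enumerate}

\subsection{Related directions}

As in \cite{And}, the data have compact support, the principal part is diagonal, and every term in the equation for a wave contains that wave. Each wave therefore stays close to the inside of its own cone, and we use this throughout. The nonlinear Maxwell equations have off-diagonal terms and are not covered. Neither are tangent cones, nor quadratic null forms in a single wave.

\section{A decay estimate}\label{sec:decay}

Let $r=|x|$, $q=r-t$, $S=t\p_t+x\cdot\nabla$ and $\Omega=x_1\p_2-x_2\p_1$. We write
\[
|F|_{a,k}=\sum_{j\le a,\ |\alpha|\le k}|\p^\alpha S^jF|,
\]
where $\p$ includes time derivatives. The forward solution of $\Box g=F$ is $\G F$, and $J^-(P)$ is the causal past of a point $P$.

\begin{proposition}\label{prop:decay}
Let $0<\beta<1$ and $1\le D\le4T$. Let $F$ be smooth and supported in $\{T/2\le t\le 2T,\ q\le D\}$, and let $g=\G F$. At every point $P=(t,x)$,
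\begin{equation}\label{eq:decay}
|g|+\la q\ra|\p g|+T^{-1/2}|\Omega g|\lesssim D^2t^{-1/2}\la q\ra^{-1/2}\int_{J^-(P)}\omega\,|F|_{2,2}\,dx'dt' .
\end{equation}
Here, for a point $x_*$ depending only on $P$, $D$ and $t'$,
\begin{equation}\label{eq:omega}
\omega=1+\min\left(\frac{T}{|x'-x_*|},\ \frac{T^\beta D\la q'\ra}{\big||x'|-|x_*|\big|^{1-\beta}|x'-x_*|^{\beta}}\right).
\end{equation}
\end{proposition}

\begin{proof}
Replace $t$ by $t+2D$. This replaces $S$ by $S+2D\p_t$ and $q$ by $q-2D$. On the support of $g$ we have $q-2D\le-1$ and $\la q\ra\lesssim|q-2D|\lesssim D\la q\ra$. We work in the new coordinates.

Let $s=\sqrt{t^2-r^2}$, and write $P=sy$ and $P'=s'y'$ with $y,y'$ on the unit hyperboloid $\mathbb H$. Let $d$ be the hyperbolic distance from $y$ to $y'$, and define $\lambda$ by $s'=se^{-d-\lambda}$. Then $P'\in J^-(P)$ exactly when $\lambda\ge0$, and
\[
(t-t')^2-|x-x'|^2=s^2(1-e^{-\lambda})(1-e^{-\lambda-2d})=:s^2k(\lambda,d)^{-2}.
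\]
With $\Phi=s^3F$, the fundamental solution gives
\[
s\,g(P)=-\frac1{2\pi}\int_{\mathbb H}\int_0^\infty k(\lambda,d)\,\Phi(se^{-d-\lambda}y')\,d\lambda\,dy' .
\]
The function $k+|\p_dk|$ is bounded for $\lambda\ge1$, and its integral over $0<\lambda<1$ is $O(1+1/d)$. A derivative of $\Phi(se^{-d-\lambda}y')$ in $\log s$, $d$ or $\lambda$ is $\pm S\Phi$. For $\lambda<1$, we bound $|\Phi|+|S\Phi|$ by $\int_0^\infty(|S\Phi|+|S^2\Phi|)\,d\lambda$.

We have $|\nabla_yd|\le1$. By rotation invariance, $|\Omega_yd|=|\Omega_{y'}d|\le r'/s'\lesssim T^{1/2}$ on the support of $F$. Since $(s')^3d\lambda\,dy'=dx'dt'$, it follows that
\[
|g|+|Sg|+|\nabla_yg|+T^{-1/2}|\Omega g|\lesssim s^{-1}\int_{J^-(P)}(1+1/d)|F|_{2,0}\,dx'dt' .
\]
Moreover, $s^2\approx t|q|$ and $|q||\p g|\lesssim|Sg|+|\nabla_yg|$.

It remains to bound $1/d$. Let $v=x/t$, $v'=x'/t'$ and $x_*=t'v$. In the Klein model, $d\ge|v-v'|$ and $d\ge|\operatorname{artanh}|v|-\operatorname{artanh}|v'||$. Hence $d\gtrsim|x'-x_*|/T$, and $d\gtrsim||x'|-|x_*||/|q'|$ when $d\le1$. The first bound, and a weighted geometric mean of the two, give $1+1/d\lesssim\omega$.
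\end{proof}

\section{A simple example of instability}\label{sec:example}

The following system has one mixed quadratic term. It is triangular, so all of its smooth solutions are global.

\begin{proposition}\label{prop:unstable}
Let $\lambda_1<1<\lambda_2$, and consider
\[
\Box'\phi=0,\qquad \Box\psi+(\p_t\phi)(\p_t\psi)=0 .
\]
There are smooth data supported in the unit ball, arbitrarily small in any given Sobolev norm, for which $\sup_{t\ge1}t^{-M}\|\p\psi(t)\|_{L^2}=\infty$ for every $M$.
\end{proposition}

\begin{proof}
Let $\bar r$ be the radial function of $\Box'$. After a rotation, $v_0=(1,0)$ satisfies $\bar r(v_0)=1$. Along the ray $x=y+tv_0$, the function $\bar r-t$ tends to $\ell(y)=\nabla\bar r(v_0)\cdot y$. Take $\phi(0)=0$ and $\p_t\phi(0)=f\ge0$, where $f\ne0$ is small and supported in the open unit ball. The radiation field expansion \cite[Section 6.2]{Hor} gives
\[
t^{1/2}\p_t\phi(t,y+tv_0)\to-F'(\ell(y)),\qquad F(q)=c\int(\ell(y')-q)_+^{-1/2}f(y')\,dy',
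\]
locally uniformly in $y$, with $c>0$. The function $F$ vanishes at $\max_{\operatorname{supp}f}\ell$ and is positive below this value. Thus the limit is positive for $y$ in some closed ball $B$ inside the unit ball. Put $b=\p_t\phi$ and
\[
\Theta(t,y+tv_0)=\frac12\int_0^tb(t',y+t'v_0)\,dt' .
\]
Then $|\Theta|\le C\sqrt t$, and $\Theta\ge c_0\sqrt t-C$ for $y\in B$.

Suppose that every $\psi$ with smooth data supported in the closed unit ball obeys some polynomial bound. By Baire's theorem there is one $M\ge1$ such that $\|\p\psi(t)\|_{L^2}$ is at most $C(1+t)^M$ times the $C^M$ norm of the data. We test this on
\[
\psi_\nu=e^{i\nu(x_1-t)+\Theta}\sum_{j=0}^K\nu^{-j}a_j .
\]
Here $a_0=a(x-tv_0)$ with $0\ne a\in C_c^\infty(B)$, and the other amplitudes vanish at $t=0$ and solve
\[
2i(\p_t+\p_1)a_j=e^{-\Theta}(\p_t^2-\Delta-b\p_t)(e^\Theta a_{j-1}).
\]
All derivatives of $\Theta$ and $a_j$ grow at most polynomially in $t$. The error in the equation is $O(\nu^{-K}(1+t)^{C_K}e^{C\sqrt t})$. Since $|b|\lesssim(1+t)^{-1/2}$, the energy estimate bounds the difference between $\psi_\nu$ and the exact solution with the same data by a quantity of the same form, with $C$ independent of $K$.

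Choose $\nu=e^{c_0\sqrt t/(2M)}$, and then $K$ so large that this difference tends to zero as $t\to\infty$. We have $\|\p\psi_\nu(t)\|_{L^2}\gtrsim\nu e^{c_0\sqrt t}=\nu^{2M+1}$, while the data have size $O(\nu^{M+1})$. This is a contradiction. The equation for $\psi$ is linear, so its data can be taken real and arbitrarily small.
\end{proof}

\section{Anisotropic systems with quadratic nonlinearities}\label{sec:main}

Let $A_1,\dots,A_m$ be positive definite $2\times2$ matrices, and put
\[
\Box_I=g_I^{\alpha\beta}\p_\alpha\p_\beta=-\p_t^2+A_I^{ij}\p_i\p_j,\quad r_I=\sqrt{x\cdot A_I^{-1}x},\quad q_I=r_I-t,\quad K_I=\{r_I\le1\}.
\]
For $u=(u_1,\dots,u_m)$, we consider
\begin{equation}\label{eq:system}
\Box_Iu_I+h_I^{\alpha\beta}(\p u)\p_\alpha\p_\beta u_I+f_I^\alpha(\p u)\p_\alpha u_I=0 .
\end{equation}
The coefficients are smooth, $h_I$ is symmetric, and
\[
h_I^{\alpha\beta}=\sum_{J\ne I}h_{IJ}^{\alpha\beta\gamma}\p_\gamma u_J+O(|\p u|^2),\qquad f_I^\alpha=O(|\p u|^2).
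\]
We make three assumptions.
\begin{enumerate}
\item[(H1)] The ellipses $\p K_I$ are pairwise nowhere tangent, and no three have a common point.
\item[(H2)] The cubic interaction of each wave with itself is null. That is, let $h_{I,2}(\p u_I)$ and $f_{I,2}(\p u_I)$ be the quadratic parts of $h_I$ and $f_I$ when the other waves vanish. Then $h_{I,2}^{\alpha\beta}(\zeta)\zeta_\alpha\zeta_\beta=f_{I,2}^\alpha(\zeta)\zeta_\alpha=0$ for every $g_I$-null covector $\zeta$.
\item[(H3)] For each $I$ there is a quadratic form $Q_I(v)$, smooth in $v\in\R^2$ and positive on nonzero $g_I$-null covectors, with the following property. For $J\ne I$ and $v=x/t\in\p K_J$, the form $h_{IJ}^{\alpha\beta\gamma}\p_\gamma q_J$ is a linear combination of $Q_I(v)$ and $g_I$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume (H1)--(H3), and let $0<\delta\le1/100$. There exist $N$ and $\e_0>0$ such that the following holds. If the data are smooth, supported in the unit ball, and satisfy
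\[
\|u(0)\|_{H^N}+\|\p_tu(0)\|_{H^{N-1}}\le\e\le\e_0,
\]
then \eqref{eq:system} has a smooth solution for all $t\ge0$, and
\[
|\p u_I|\le C\e(1+t)^{-1/2}(1+|q_I|)^{-3/2+\delta}.
\]
Moreover, there are solutions of $\Box_Iu_I^+=0$ with $\|\p(u_I-u_I^+)(t)\|_{L^2}\le C\e(1+t)^{-1/300}$.
\end{theorem}

We comment on the assumptions.
\begin{enumerate}
\item For two waves with operators $\Box$ and $\Box'$, (H1) is the condition $\lambda_1,\lambda_2\ne1$ of \cite{And}. The system there has no quadratic terms and no cubic self-interaction, so it satisfies (H2) and (H3).
\item (H3) holds, for any $m$, if the quadratic terms in the equation for $u_I$ are $a_I(\p u)\p_t^2u_I$ or $a_I(\p u)A_I^{ij}\p_i\p_ju_I$, with $a_I$ any linear function of the derivatives of the other waves. This gives the theorem in the introduction.
\item For $m=2$, (H3) holds whenever $h_{IJ}^{\alpha\beta\gamma}\zeta_\alpha\zeta_\beta\zeta'_\gamma\ne0$ for all nonzero $g_I$-null $\zeta$ and $g_J$-null $\zeta'$. Indeed, take $Q_I=\pm h_{IJ}^{\alpha\beta\gamma}\p_\gamma q_J$ on $\p K_J$ and extend it by a partition of unity. The theorem therefore covers an \emph{open} set of coefficients $h_{IJ}$.
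\item By the blow up results of \cite{Ali99,AliII}, applied with all but one wave equal to zero, restrictions on the quadratic and cubic self-interactions are necessary. By Proposition~\ref{prop:unstable}, general linear terms cannot be allowed in $f_I$.
\end{enumerate}

\subsection{Description of the proof}

We use a bootstrap argument with a pointwise assumption and an $L^2$ assumption, both involving many powers of $S$. The pointwise assumption yields a top order energy bound which grows like a fixed power of $t$ (Section~\ref{sec:top}). Only this step uses (H3). By interpolation, we may afterwards lose a bounded number of derivatives in any estimate that gains a power of $t$. Section~\ref{sec:scaling} improves the $L^2$ assumption and shows that each wave is negligible slightly outside its flat cone. This allows us to apply Proposition~\ref{prop:decay} with a small $D$ in Section~\ref{sec:closing}.

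\subsection{Notation and parameters}

After a rescaling $u\mapsto\lambda^{-1}u(\lambda t,\lambda x)$ and a translation, we pose the data at $t=1$ with support in $\bigcap K_I$. We work on an interval of existence $[1,T_*]$ with $T_*\ge8$. Put
\[
v=x/t,\qquad L=S/t=\p_t+v\cdot\nabla,\qquad W_I=\la q_I\ra^{-3/2+\delta}.
\]
The symbol $\bp_I$ denotes either of the good derivatives $\p_i+(\p_ir_I)\p_t$. They span the tangent spaces of the level sets of $q_I$, and we use them only where $r_I\ge t/4$. Modulo good derivatives, $\p_\alpha=-(\p_\alpha q_I)\p_t$.

In schematic formulas, $c$ denotes a smooth function of $v$, and finite sums of terms of the same form are suppressed. When working with the equation for $u_I$, we change variables so that $A_I$ is the identity, and we drop the index from $\Box_I$, $g_I$, $r_I$ and $q_I$. The index $J$ is always different from $I$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Fix also a smooth dyadic partition $1=\chi_0(t)+\sum_{T\ge4}\chi_T(t)$, with $\chi_T$ supported in $[T/2,2T]$. The \emph{slab} associated with $T$ is the set where $t\in[T/4,2T]\cap[1,T_*]$. The operators $P_\nu$, $\nu\in2^{\mathbb Z}$, are spatial Littlewood--Paley projections.

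The parameters are
\[
\beta=\delta/200,\qquad\kappa=\beta/100,\qquad\sigma=11/40,\qquad n=\lceil3N/4\rceil,\qquad\e_1=\e^{3/4}.
\]
We choose an integer $A$ large in terms of $\kappa$, then $N$ large in terms of $A$ and the system, and finally $\e$ small. Implicit constants do not depend on $\e$, $T$ or $T_*$.

\subsection{Geometry of the cones}

\begin{lemma}\label{lem:geo}
There are $c_0>0$ and neighborhoods $U_{IJ}$ of $\p K_J\cap K_I$ with the following properties.
\begin{enumerate}
\item The vector field $\mathbf n=g_I^{\alpha\beta}\p_\alpha q_J\,\p_\beta$ satisfies $\mathbf nq_J\ge c_0$ for $v\in U_{IJ}$. There the level sets of $q_J$ are timelike for $g_I$, and
\begin{equation}\label{eq:frames}
\p=c\,\mathbf n+c\,\bp_J,\qquad\p^2=c\,\Box_I+c\,\bp_J\p .
\end{equation}
\item For $v\in U_{IJ}$,
\begin{equation}\label{eq:third}
\p^3=c\,L\p^2+c\,\Box_I\p+c\,\Box_J\p .
\end{equation}
\item There is a vector field $X=X_I$, with coefficients smooth in $v$, which is future timelike for $g_I$ on $K_I$ and satisfies $Xq_J=0$ on $U_{IJ}$ for all $J\ne I$.
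\item Where $|q_I|,|q_J|\le c_0t$, we have $|t^{-1}\Omega q_J|\ge c_0$, and hence $\p=c\,t^{-1}\Omega+c\,\bp_J$. In particular, the integral of $W_J$ over any circle $\{t,r\text{ constant}\}$ with $|q_I|\le c_0t$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\p K_J\cap K_I$. By (H1), the tangent line of $\p K_J$ at $v$ meets the interior of $K_I$. Thus the tangent plane of the cone $q_J=0$ contains a $g_I$-timelike vector, and $g_I(dq_J,dq_J)>0$. Since $\Box_I=g_I(dq_J,dq_J)\p_t^2+c\,\bp_J\p$, this gives the first statement.

Next, restrict the symbols to the plane $\tau+v\cdot\xi=0$, where the symbol of $L$ vanishes. This plane is tangent to the dual cone of $g_J$ along $dq_J$. In suitable linear coordinates $(\eta_1,\eta_2)$ on it, the symbol of $\Box_J$ is $\eta_2^2$, and the symbol of $\Box_I$ has a nonzero $\eta_1^2$ coefficient. Every cubic form lies in the ideal generated by these two. This surjectivity persists for nearby $v$, and a smooth right inverse gives \eqref{eq:third}.

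The conditions on $X$ are convex, so it suffices to construct $X$ near each $v\in K_I$. If $v$ lies on at most one $\p K_J$, use the timelike tangent plane just found, or $\p_t$ if there is none. If $v$ lies on $\p K_J$ and $\p K_{J'}$, then it is interior to $K_I$ by (H1). The covectors $dq_J$ and $dq_{J'}$ are independent there, and their common kernel is spanned by the timelike vector $L$. Nearby, the common kernel is still a timelike line. We now shrink the sets $U_{IJ}$. The last statement is transversality.
\end{proof}

Fix cutoffs $\chi_{IJ}(v)$ supported in $U_{IJ}$ and equal to $1$ near $\p K_J\cap K_I$.

\subsection{Additional linear estimates}\label{sec:linear}

In this subsection, spacetime norms are taken on the slab of $T$, and $R=T^{1/8}$. Define
\[
\|w\|_{Y_{IJ}}=\sup_\Sigma\|w\|_{L^2(\Sigma)},\qquad\|F\|_{Y_J^*}=\int\|F\|_{L^2(\{q_J=a\})}\,da .
\]
Here $\Sigma$ ranges over all spacetime translates of the surfaces $\{q_J=a,\ v\in U_{IJ},\ T/4\le t\le2T\}$, intersected with the slab. Because of the translations, spatial convolution with an $L^1$ kernel is bounded on $Y_{IJ}$. The norm for the wave $u_I$ is
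\[
\|w\|_{E_I(T)}=\sup_\nu\max(1,\nu^{-\sigma})\Big(\|P_\nu\p w\|_{L^\infty L^2}+(T\nu)^{-1/4}\sum_J\|P_\nu\p w\|_{Y_{IJ}}\Big).
\]
We write $E_I^k(T)$ when derivatives of order at most $k$ are included, and $E_I^k$ for the supremum over dyadic $T\ge1$. Summing in $\nu$ gives
\begin{equation}\label{eq:sum}
\|\p w\|_{L^\infty L^2}+T^{-1/4}\|\p w\|_{Y_{IJ}}\lesssim\|w\|_{E_I^1(T)} .
\end{equation}
Bernstein's inequality on an ellipse, and its dual, give
\begin{equation}\label{eq:bern}
\|P_\nu w\|_{Y_{IJ}}+\|P_\nu w\|_{L^2(\{q_I=a\})}\lesssim\nu^{1/2}\|w\|_{L^2},\qquad\|P_\nu F\|_{L^2}\lesssim\nu^{1/2}\|F\|_{Y^*},
\end{equation}
where $Y^*$ may refer to any of the cones.

\begin{lemma}\label{lem:mor}
For every $w$,
\[
\|\chi_{IJ}\mathbf nw\|_{L^2(|q_J|\le2R)}\lesssim T^{3/16}\Big(\||w|_{0,1}\|_{L^\infty L^2}+T^{-1/4}\|w\|_{Y_{IJ}}+T^{1/4}\|\Box w\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
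We may assume that $w$ is real and that the bracket equals $1$. Let $H$ be bounded with $H'=\chi(|\cdot|/2)$, and use the multiplier $\chi_{IJ}^2H(q_J/R)\mathbf nw$. Derivatives of $\chi_{IJ}$ and of the coefficients of $\mathbf n$ are $O(1/T)$, so
\[
\frac1R\int\chi_{IJ}^2H'\Big((\mathbf nw)^2-\frac12(\mathbf nq_J)g(dw,dw)\Big)\lesssim1+\|\Box w\|_{L^2}\|\p w\|_{L^2}\lesssim T^{1/4}.
\]
Let $b=\chi_{IJ}^2H'\,\mathbf nq_J$. Then $\Box b=O(R^{-2})$ is supported where $|q_J|\le4R$. The identity $g(dw,dw)=\frac12\Box(w^2)-w\Box w$ gives
\[
\Big|\int b\,g(dw,dw)\Big|\lesssim R^{-1}\|w\|_{Y_{IJ}}^2+\|w\|_{L^2}\|\Box w\|_{L^2}+1\lesssim T^{3/8}.
\]
Since $RT^{1/4}=T^{3/8}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:free}
Let $z=e^{\pm it|D|}P_\nu z_0$ with $\|z_0\|_{L^2}=1$, and let $m_\nu=\min(1,\nu^\sigma)\la\nu\ra^2$. Then
\begin{equation}\label{eq:trace}
\|z\|_{Y_{IJ}}\lesssim\min\big((T\nu)^{1/4},T\nu\big)\lesssim T^\sigma m_\nu,
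\end{equation}
and
\[
\|z\|_{L^2(\{q=a\})}\lesssim T^{1/2}m_\nu,\qquad\|\bp_Iz\|_{L^2(\{q=a\})}\lesssim m_\nu,\qquad\|\chi_{IJ}\mathbf nz\|_{L^2(|q_J|\le2R)}\lesssim T^{9/40}m_\nu .
\]
\end{lemma}

\begin{proof}
The bound $T\nu$ follows from $|z|\lesssim\nu$. For the bound $(T\nu)^{1/4}$, cover $\Sigma$ by boundedly many pieces. After a rotation, each is a graph $x_2=\Gamma(t,x_1)$ over a rectangle, with $|\p_t\Gamma|\le1-4\eta$ and $|\p_1\Gamma|\le\eta^2$ for a small fixed $\eta$. The composition of the restriction operator with its adjoint has a kernel bounded by
\[
C\nu^2\la\nu(t-t')\ra^{-1/2}\big\la\nu(|x-x'|-|t-t'|)\big\ra^{-2}.
\]
Fix $t,t',x'$. Where $|x-x'|\ge(1-\eta)|t-t'|$, we have $|x_1-x_1'|\gtrsim|x-x'|$, and $|x-x'|$ increases with $|x_1-x_1'|$ at a rate bounded below. The rest of the curve has length $O(|t-t'|)$. In both regions the last factor has integral $O(1/\nu)$. Schur's test bounds the composition by $\nu\int_0^{2T}(\nu t)^{-1/2}dt\lesssim(T\nu)^{1/2}$, which proves \eqref{eq:trace}.

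The next two estimates are \eqref{eq:bern} and the energy flux through a light cone. Finally, Lemma~\ref{lem:mor} and \eqref{eq:trace} bound the last norm by $\min\big(T^{3/16}\la\nu\ra,\ R^{1/2}\nu(T\nu)^{1/4}\big)$. This is at most $CT^{3/16+\sigma/8}m_\nu$.
\end{proof}

For $F$ supported in $T/2\le t\le2T$, consider decompositions
\[
F=F_0+\bp_IG_0+\sum_J\big(F_J+\p_\alpha(\chi_{IJ}\mathbf n^\alpha G_J)\big).
\]
All pieces are supported in the same time interval. The functions $F_J$ and $G_J$ are supported where $v\in U_{IJ}$, and $G_J$ also where $|q_J|\le2R$. Let $\|F\|_*$ be the infimum of
\[
T^{1/2}\|F_0\|_{Y_I^*}+\||G_0|_{0,1}\|_{Y_I^*}+\sum_J\Big(T^\sigma\|F_J\|_{Y_J^*}+T^{9/40}\||G_J|_{0,1}\|_{L^2}\Big).
\]

\begin{proposition}\label{prop:duhamel}
We have $\|\G F\|_{E_I}\lesssim T^\kappa\sum_{|\alpha|\le2}\|\nabla^\alpha F\|_*$.
\end{proposition}

\begin{proof}
The two derivatives absorb a factor $\la\nu\ra^2$. It therefore suffices to bound
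\[
\int_{t'<t}e^{\pm i(t-t')|D|}P_\nu F(t')\,dt'
\]
by $T^\kappa m_\nu\|F\|_*$, in $L^\infty L^2$ and in the normalized trace norms on each slab. For a piece of the form $\p_\alpha(V^\alpha G)$, we integrate by parts and put $V$ on the propagator. The boundary term is $P_\nu(V^0G)(t)$. It obeys the required bounds by \eqref{eq:bern} and Sobolev's inequality in $t$, since $\sigma<1/2$.

Suppose first that the restriction $t'<t$ is dropped. The integral is then a free wave. By duality and Lemma~\ref{lem:free}, its $L^2$ norm is $O(m_\nu\|F\|_*)$, and \eqref{eq:trace} controls its traces. Truncating the pieces in time gives the retarded $L^\infty L^2$ bound.

For the retarded traces we use the Christ--Kiselev lemma \cite{CK}. It states that if an integral operator maps $L^p(\R;B_1)$ to $L^2(\R;B_2)$ with $p<2$, then so does its restriction to $t'<t$, with norm larger by a factor depending only on $p$. For the pieces measured in $Y^*$, we apply it on each level set and integrate in $a$. By Bernstein's inequality, each of the four quantities in Lemma~\ref{lem:free} is $O(m_\nu)$ when $L^2_t$ is replaced by $L^\infty_t$. By interpolation, the four bounds involving $m_\nu$ hold in $L^{p'}_t$. H\"older's inequality in $t'$ then costs $T^{1/p-1/2}$, which is $T^\kappa$ for a suitable $p$.
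\end{proof}

\subsection{Bootstrap assumptions}

We say that $\mathcal D(a,k,\eta)$ holds if, for all $I$,
\[
|u_I|_{a,k}+\la q_I\ra|\p u_I|_{a,k}\lesssim\e_1t^{-1/2+\eta}\la q_I\ra^{-1/2+\delta}.
\]
We assume that, on $[1,T_*]$,
\begin{align}
&\mathcal D(A,n,0)\text{ holds with constant }1,\label{B1}\\
&\|S^ju_I\|_{E_I^n}\le\e_1\quad\text{for all $I$ and all }j\le2A.\label{B2}
\end{align}
We shall improve $\e_1$ to $C\e$ in both. Local existence theory \cite[Section 6.4]{Hor} gives the improved bounds for $t\le8$, and it continues the solution as long as $\p u$ is small and $\p^2u$ is bounded. Global existence then follows by continuity.

Write \eqref{eq:system} as $\Box_Iu_I=V_Iu_I$, where $V_I=-h_I^{\alpha\beta}\p_\alpha\p_\beta-f_I^\alpha\p_\alpha$ is regarded as a linear operator. Its coefficients are $O(\e_1t^{-1/2})$. By finite speed of propagation, $u_I$ is supported in
\begin{equation}\label{eq:support}
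q_I\le C\e_1t^{1/2}.
\end{equation}
In this region $v$ is within $O(\e_1)$ of $K_I$. Hence $X_I$ is uniformly timelike there, and $|q_J|\gtrsim t$ wherever $\chi_{IJ}\ne1$.

By Taylor's formula, $V_Iu_I$ is a sum of terms
\begin{equation}\label{eq:terms}
\p u_J\,\p^2u_I,\qquad\Phi(\p u)\,\p u_J\,\p u\,\p^ku_I,\qquad\mathcal C(\p u_I,\p u_I,\p^ku_I),\qquad\Phi(\p u_I)(\p u_I)^3\p^ku_I .
\end{equation}
Here $k\in\{1,2\}$, $\Phi$ is smooth, and $\mathcal C$ is a trilinear null form with constant coefficients. Applying $\p^\alpha S^j$ to $\mathcal C$ distributes the vector fields among its arguments. By (H2), where $r\ge t/4$ the form $\mathcal C$ is a sum of products in which one derivative is good.

Although we do not commute with rotations, the good derivatives decay faster.

\begin{lemma}\label{lem:good}
Suppose that $\mathcal D(a+1,k+2,\eta)$ holds with $0\le\eta\le\kappa$. Let $w=\p^\alpha S^ju_I$ with $j\le a$ and $|\alpha|\le k$. Then $|\bp_Iw|\lesssim\e_1t^{-1+3\eta}$. If $|\alpha|\ge1$, then $|\bp_Iw|\lesssim\e_1t^{-1+3\eta}\la q_I\ra^{-1+\delta}$.
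\end{lemma}

\begin{proof}
We suppress the factor $\e_1t^{3\eta}$. Where $|q|\ge c_0t$, every derivative of $w$ obeys these bounds. Elsewhere, the identity $t(\p_t+\p_r)=S-q\p_r$ handles $\p_t+\p_r$. Let $e=r^{-1}\Omega$. The same identity and the polar form of $\Box$ give
\[
|e^2w|\lesssim|\Box w|+t^{-1}(|\p Sw|+|\p w|+|q||\p^2w|)\lesssim|\Box w|+t^{-3/2}\la q\ra^{-1/2+\delta}.
\]
By \eqref{eq:terms}, $|\Box w|\lesssim t^{-1}W_I\sum_JW_J+t^{-3/2}W_I$. The mean value theorem on a circular arc of length $\ell\le t^{1/2}$, and Lemma~\ref{lem:geo}(4), yield
\[
|ew|\lesssim\ell^{-1}\sup|w|+\int|e^2w|\lesssim\ell^{-1}\sup|w|+\ell t^{-3/2}\la q\ra^{-1/2+\delta}+t^{-1}W_I .
\]
Take $\ell=t^{1/2}$ in general, and $\ell=(t/\la q\ra)^{1/2}$ when $|\alpha|\ge1$.
\end{proof}

In particular, in the region \eqref{eq:support},
\begin{equation}\label{eq:tangent}
|X_I\p^\alpha u_J|+|L\p^\alpha u_J|\lesssim\e_1/t\qquad(|\alpha|\le n-2).
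\end{equation}

\subsection{The top order energy}\label{sec:top}

Fix $I$, and let $P=\Box+h_I^{\alpha\beta}\p_\alpha\p_\beta$ and $\|z\|_\gamma^2=\int_1^{T_*}\!\int t^{-2\gamma-1}|z|^2\,dx\,dt$.

\begin{lemma}\label{lem:energy}
There is $\gamma_0\ge1$, depending only on the system, with the following property. Let $\gamma\ge\gamma_0$, let $z$ be supported in \eqref{eq:support}, and suppose that $Pz=F+LG$. Then
\[
\|\p^2z\|_\gamma\lesssim_\gamma\||\p z(1)|_{0,1}\|_{L^2}+\|\p z\|_\gamma+\|t|F|_{0,1}\|_\gamma+\|t^{1/2}\la q\ra^{3/4}|G|_{0,2}\|_\gamma .
\]
\end{lemma}

\begin{proof}
We first put the equation in variational form. A quadratic form which is positive on the null cone becomes positive definite after adding a multiple of $g$ (Finsler's lemma). By a partition of unity, we may thus assume that $Q_I=\sum_{l=0}^2k_l\otimes k_l$ for a frame $k_l$ depending smoothly on $v$. Near the cone of $u_J$, write $\p_\gamma u_J=-(\p_\gamma q_J)\p_tu_J$ plus a good derivative. By (H3) and Lemma~\ref{lem:good},
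\[
g+h_I=(1+\lambda)(g+aQ_I+\rho),\qquad|\rho|_{0,1}\lesssim\e_1/t,
\]
where $a$ and $\lambda$ are sums of terms $c\,\p_tu_J$. Here the error from evaluating (H3) off the cone is $O(|q_J|t^{-1}|\p u_J|)$, and it is included in $\rho$.

Divide the equation by $1+\lambda$ and apply $k_l$. With $z_l=k_lz$ and $G_l=k_l(G/(1+\lambda))$, we get
\[
\p_\alpha\Big((g+\rho)^{\alpha\beta}\p_\beta z_l+a\,k_l^\alpha\sum_ik_iz_i\Big)=LG_l+O\big(|F|_{0,1}+t^{-1}|\p z|_{0,1}+t^{-1}|G|_{0,1}\big).
\]
The left side is the Euler--Lagrange expression of
\[
\Lambda=-\frac12\sum_l(g+\rho)(dz_l,dz_l)-\frac a2\Big(\sum_ik_iz_i\Big)^2 .
\]
Let $\mathsf T^\alpha_\beta=\sum_l\frac{\p\Lambda}{\p(\p_\alpha z_l)}\p_\beta z_l-\delta^\alpha_\beta\Lambda$ be its stress tensor. We integrate the divergence of $\mathsf T^\alpha_\beta M^\beta$, where
\[
M=t^{-2\gamma}\big(X+H(q)L\big),\qquad H(q)=\int_{-\infty}^q\la y\ra^{-3/2}dy .
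\]
Since $L$ is future causal on $K_I$, the field $X+HL$ is uniformly timelike in \eqref{eq:support}. The energy density is therefore comparable to $t^{-2\gamma}\sum|\p z_l|^2$.

The derivative of $t^{-2\gamma}$ gives a good bulk term comparable to $\gamma\sum\|\p z_l\|_\gamma^2$. Derivatives of the coefficients of $X$ and $L$ are $O(1/t)$. So are the derivatives of the coefficients of $\Lambda$ along $X$ and $L$, by \eqref{eq:tangent}. These terms are absorbed if $\gamma_0$ is large. The derivative of $H$ contributes $t^{-2\gamma}\la q\ra^{-3/2}$ times
\[
\mathsf T^\alpha_\beta\,\p_\alpha q\,L^\beta=-\sum_l|Lz_l|^2+O\Big(\sum_{l,i}\big(|q|t^{-1}|\p z_l|^2+\e_1t^{-1/2}|\p z_l||Lz_i|\big)\Big),
\]
because $Lq=q/t$. The errors are absorbed by the Cauchy--Schwarz inequality. We thus control $\sum\|\p z_l\|_\gamma^2$, the energy at $T_*$, and $\sum\int t^{-2\gamma}\la q\ra^{-3/2}|Lz_l|^2$.

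It remains to treat $\int LG_l\,Mz_l$. Let $B^{\alpha\beta}=L^\alpha M^\beta-M^\alpha L^\beta$. This tensor does not involve $H$, so its derivatives are $O(\gamma t^{-2\gamma-1})$. We have
\[
LG_l\,Mz_l=MG_l\,Lz_l+\p_\alpha(G_lB^{\alpha\beta}\p_\beta z_l)-G_l(\p_\alpha B^{\alpha\beta})\p_\beta z_l .
\]
The first term is paired with the weighted norm of $Lz_l$, and the last with $\|\p z_l\|_\gamma$. The boundary terms are handled by the energy and Sobolev's inequality in $t$ for $G_l$. Finally, $|\p^2z|\lesssim\sum|\p z_l|+|\p z|$.
\end{proof}

\begin{proposition}\label{prop:top}
For $1\le|\alpha|\le N-1$, we have $\|\p^\alpha u(t)\|_{L^2}\lesssim\e_1t^{\gamma_0+1}$.
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_0$, and set
\[
\cN=\sum_{1\le|\alpha|\le N}\|\p^\alpha u\|_\gamma,\qquad\cR=\e+\e_1\cN+\sum_{1\le|\alpha|\le N-1}\|\p^\alpha u\|_\gamma .
\]
Fix $I$. For $0\le j\le N-2$, let $\cN_j=\|\p^{N-j}S^ju_I\|_{\gamma+j}$, and let $\cN_{N-1}=0$. We claim that
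\begin{equation}\label{eq:descent}
\cN_j\lesssim\cN_{j+1}+\cR .
\end{equation}
This gives $\cN\lesssim\cR$. Interpolating the lower order terms between $\cN$ and $\|\p u\|_\gamma\lesssim\e_1$ yields $\cN\lesssim\e_1$, and Sobolev's inequality in $t$ finishes the proof.

To prove \eqref{eq:descent}, let $p=N-2-j$ and $z=X^pS^ju_I$. Call a source $F$ \emph{acceptable} if $\|t|F|_{0,1}\|_{\gamma+j}\lesssim\cR$. Apply $X^p(S+2)^j$ to the equation, recalling that $\p^2S^j=(S+2)^j\p^2$. In any product, at most one factor has more than $N/2+3$ derivatives, and \eqref{B1} applies to the others. Thus all cubic and higher terms are acceptable, and so is $h_I[\p^2,X^p]S^ju_I$. Two kinds of terms remain in $Pz$.

\emph{Quadratic terms.} These have the form $c(Z'\p u_J)(Z''\p^2u_I)$, where $Z'$ and $Z''$ are products of $X$ and $S$, and $Z'$ is not the identity. If $Z'$ has order at most $N/2$, the term is acceptable by \eqref{eq:tangent}. Otherwise we expand the vector fields. Up to acceptable terms, we are left with
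\[
t^jb\,\p^ku_J,\qquad b=c\,\chi_{JI}\,\p^\alpha u_I,\quad 3\le k\le N-1,\quad2\le|\alpha|\le N/2 .
\]
The cutoff may be inserted because $|q_I|\gtrsim t$ on the support of $(1-\chi_{JI})u_J$. By \eqref{eq:third}, we may replace $\p^ku_J$ by $L\p^{k-1}u_J$, $\Box\p^{k-2}u_J$ or $\Box_J\p^{k-2}u_J$. The last choice gives a cubic term. For the other two, Lemma~\ref{lem:good} and the equation show that $\bp_Ib$, $Lb$, $\Box b$ and their first derivatives are $O(\e_1/t)$. Also,
\[
g(db,dw)=-(\p_tb)Lw+O\big((|\bp_Ib|+|q|t^{-1}|\p b|)|\p w|\big).
\]
Up to acceptable terms, it follows that
\[
t^jbL\p^{k-1}u_J=L(t^jb\,\p^{k-1}u_J),\qquad t^jb\,\Box\p^{k-2}u_J=P(t^jb\,\p^{k-2}u_J)+2L(t^j\p_tb\,\p^{k-2}u_J).
\]
We subtract the corrections $t^jb\,\p^{k-2}u_J$ from $z$, which changes the norms of $z$ in Lemma~\ref{lem:energy} by $O(\cR)$. The terms under $L$ form $G$. Since $t^{1/2}\la q\ra^{3/4}|b|_{0,3}\lesssim\e_1$, their contribution is $O(\e_1\cN)$.

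\emph{The linear commutator.} Up to acceptable terms, $[\Box,X^p]S^ju_I$ is a sum of terms
\[
c\,t^{-1}\pi^{\alpha\beta}\p_\alpha\p_\beta\p^{p-1}S^ju_I,\qquad\pi^{\alpha\beta}(v)=t\big(g^{\alpha\mu}\p_\mu X^\beta+g^{\beta\mu}\p_\mu X^\alpha\big).
\]
On $|v|=1$ we have $\pi(dq,dq)=2(SX^\beta)\p_\beta q=0$. Substituting $\p_t=L-v\cdot\nabla$, we find for any $w$ that
\[
\pi^{\alpha\beta}\p_\alpha\p_\beta w=\tilde\pi^{ik}\p_i\p_kw+O(|L\p w|),\qquad(\delta^{ik}-v^iv^k)\p_i\p_kw=\Box w+O(|L\p w|),
\]
where $\tilde\pi^{ik}v_iv_k=0$ on $|v|=1$. For $|v|\le1$, the form $|m|^2-|mv|^2$ on symmetric matrices $m\ne0$ is nonnegative. It vanishes only when $|v|=1$ and $m$ is a multiple of $v\otimes v$. By compactness, for every $\eta>0$,
\[
|\tilde\pi^{ik}m_{ik}|^2\le\eta^2|m|^2+C_\eta(|m|^2-|mv|^2)
\]
on a neighborhood of the unit disc. This neighborhood contains the region \eqref{eq:support} when $\e$ is small. For $m=\nabla^2w$, integration by parts gives
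\[
\int(|m|^2-|mv|^2)\,dx=\int\Delta w\,(\delta^{ik}-v^iv^k)\p_i\p_kw\,dx+O\big(t^{-1}\|\nabla w\|_{L^2}\|\nabla^2w\|_{L^2}\big).
\]
Therefore
\[
\|\pi^{\alpha\beta}\p_\alpha\p_\beta w\|_{L^2}\le2\eta\|\p^2w\|_{L^2}+C_\eta\big(\|L\p w\|_{L^2}+\|\Box w\|_{L^2}+\|\p w\|_{L^2}\big).
\]
We use this with $w=\p^pS^ju_I$. Lemma~\ref{lem:energy}, with weight $\gamma+j$, now gives
\[
\|\p^2z\|_{\gamma+j}\lesssim\eta\,\cN_j+C_\eta(\cN_{j+1}+\cR).
\]

Finally, modulo derivatives of $\Box w$, every derivative of $w$ is a spatial derivative of $(\nabla w,\p_tw)$. The symbol of $X$ does not vanish on nonzero null covectors, so $\p^2X^p$ is elliptic on this pair. Freezing coefficients gives
\[
\|\p^{p+2}w\|_{L^2}\lesssim\|\p^2X^pw\|_{L^2}+\|\p^p\Box w\|_{L^2}+\||\p w|_{0,p}\|_{L^2}.
\]
With $w=S^ju_I$, this says that $\cN_j\lesssim\|\p^2z\|_{\gamma+j}+\cR$. Taking $\eta$ small proves \eqref{eq:descent}.
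\end{proof}

The exponent $\gamma_0$ does not depend on $N$. This makes the following interpolation possible.

\begin{lemma}\label{lem:interp}
For $j\le2A$ and $T\le2T_*$, we have $\|S^ju_I\|_{E_I^{n+30}(T)}\lesssim\e_1T^\kappa$. Moreover, $\mathcal D(A+20,n+20,\kappa)$ holds.
\end{lemma}

\begin{proof}
On the support of $u$, the field $S$ costs one derivative and a factor of $t$. Proposition~\ref{prop:top} and Bernstein's inequality thus bound $\p^\alpha S^ju_I$ by $\e_1T^{2A+\gamma_0+5}$, both pointwise and in $E_I(T)$, for $|\alpha|\le N-2A-5$. The norms which make up $E_I(T)$ are translation invariant, so the Landau--Kolmogorov inequalities hold for them, with one-sided differences in $t$. Interpolating with \eqref{B2} loses $T^{C(A+\gamma_0)/N}$. The same argument on unit balls extends \eqref{B1} to order $n+20$.

The first statement gives $|u_I|_{2A,n+21}\lesssim\e_1t^2$. We now interpolate along the curves $\lambda\mapsto(e^\lambda t,e^\lambda x)$, on which the weights are comparable over unit intervals of $\lambda$. Passing from $A$ to $A+20$ powers of $S$ loses $t^{C/A}$.
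\end{proof}

\subsection{Commuting with the scaling vector field}\label{sec:scaling}

We return to a slab and to the notation of Section~\ref{sec:linear}. In the next proposition, $b=O(m)$ means $|b|_{0,3}\lesssim m$. Put
\[
[w]_I=\|w\|_{E_I^8(T)}+T^{1/4}\||\Box_Iw|_{0,6}\|_{L^2}.
\]

\begin{proposition}\label{prop:inter}
Let $w$ and $w'$ be supported in the regions \eqref{eq:support} for $I$ and $J$, with $[w]_I,[w']_J\le1$. Let $k\in\{1,2\}$. Then $\|\G(\chi_TF)\|_{E_I}\lesssim T^{-1/250}$ in each of the following cases.
\begin{enumerate}
\item[(a)] $F=\p\phi\,\p^kw$, where $\phi=O(T^{-1/2}\la q_J\ra W_J)$, $\p\phi=O(T^{-1/2}W_J)$ and $\bp_J\phi=O(T^{-1})$.
\item[(b)] $F=b\,\p w'$, where $b=O(T^{-1/2}W_I)$ and $\bp_Ib=O(T^{-1}\la q_I\ra^{-1+\delta})$.
\item[(c)] $F=b\,\p^kw$ with $b=O(T^{-1}W_J)$ or $b=O(T^{-3/2}W_I)$, or $F=b\,\p w'$ with $b=O(T^{-1}W_I)$.
\item[(d)] $F=b\,\bp_I\p^{k-1}w$, where $b=O(T^{-1}W_I)$ is supported in $r\ge t/4$ and $\bp_Ib=O(T^{-3/2}W_I)$.
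\end{enumerate}
\end{proposition}

\begin{proof}
Derivatives of $F$ are sums of terms of the same kinds. By Proposition~\ref{prop:duhamel}, it suffices to show that $\|\chi_TF\|_*\lesssim T^{-1/200}$. We omit $\chi_T$, whose derivatives are $O(1/T)$. If $|b|\le m(q_J)$, then
\[
\|bf\|_{Y_J^*}\lesssim\|m\|_{L^2}\|f\|_{L^2},\qquad\|\chi_{IJ}bf\|_{Y_J^*}\lesssim\|m\|_{L^1}\|f\|_{Y_{IJ}},
\]
and likewise with $I$ and $J$ interchanged. We use these inequalities together with \eqref{eq:sum}.

When a coefficient with the weight $W_J$ multiplies $w$, we may insert $\chi_{IJ}$. Indeed, in the remainder the coefficient is $O(T^{-2+\delta})$, and as part of $F_0$ this term contributes $T^{-1/2+\delta}$. In the same way, we insert $\chi_{JI}$ in the terms containing $w'$. The three terms in (c) then contribute $T^{\sigma-3/4}$, $T^{-1/2}$ and $T^{-1/4}$.

\emph{Case (a).} Let $z=\p^kw$, and split $F$ with $\chi(|q_J|/R)$. The part with $|q_J|\ge R$ goes into $F_J$ and contributes
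\[
T^\sigma T^{-1/2}R^{-1/2+\delta}T^{1/4}\le T^{-1/30}.
\]
In the other part, we write $\p\phi=c\,\mathbf n\phi+c\,\bp_J\phi$ and move $\mathbf n$ outside the product. This produces $G_J=c\,\chi(|q_J|/R)\phi z$, which contributes
\[
T^{9/40}T^{-1/2}R^\delta T^{1/4}\le T^{-1/50}.
\]
The remaining terms go into $F_J$. The one in which $\mathbf n$ hits $\chi(|q_J|/R)$ is estimated like the outer part. Those containing $\bp_J\phi$ or $T^{-1}\phi$ contribute $T^{\sigma-3/4}R$. The last is bounded by $|\phi||\chi_{IJ}\mathbf nz|$ on $|q_J|\le2R$. By Lemma~\ref{lem:mor}, it contributes
\[
T^\sigma T^{-1/2}R^\delta T^{3/16}\le T^{-1/30}.
\]

\emph{Case (b).} Split $w'$ at a dyadic frequency $\mu\approx T^{-39/80}$. The definition of $E_J$ gives
\[
\|P_{\le\mu}\p w'\|_{Y_{JI}}\lesssim T^{1/4}\mu^{\sigma+1/4}\lesssim T^{-1/200},
\]
so the low frequencies can be placed in $F_0$. This is the step that requires $\sigma>1/4$.

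For the high frequencies, let $z_i=\p_i\Delta^{-1}P_{>\mu}w'$. By \eqref{eq:frames} with $I$ and $J$ interchanged, on $U_{JI}$ we have
\[
\p P_{>\mu}w'=\sum_i\p\p_iz_i=c\,\Box_Jz_i+c\,\bp_I\p z_i .
\]
By \eqref{eq:bern}, $\|\Box_Jz_i\|_{Y_{JI}}\lesssim\mu^{-1/2}T^{-1/4}\lesssim T^{-1/160}$, so the first term goes into $F_0$. For the second,
\[
\||\p z_i|_{0,1}\|_{Y_{JI}}\lesssim\sum_{\nu>\mu}\nu^{-1}(T\nu)^{1/4}\min(1,\nu^\sigma)\lesssim T^{1/4}\mu^{\sigma-3/4}\lesssim T^{1/2-1/60}.
\]
We move $\bp_I$ outside the product. Then $G_0=c\,\chi_{JI}b\,\p z_i$ contributes $T^{-1/60}$. The term in which $\bp_I$ hits the coefficient goes into $F_0$ and contributes $T^{\delta-1/60}\le T^{-1/150}$.

\emph{Case (d).} Split $z=\p^{k-1}w$ at the same frequency. The low part goes into $F_0$ and contributes $T^{-1/2}\|P_{\le\mu}\p z\|_{L^2}\lesssim\mu^\sigma$. In the high part, we move $\bp_I$ outside. The two resulting terms contribute $T^{-1}\||P_{>\mu}z|_{0,1}\|_{L^2}\lesssim T^{-1/2}\mu^{\sigma-1}\lesssim T^{-1/10}$.
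\end{proof}

We now improve \eqref{B2}. Let $w=\p^\alpha S^ju_I$ with $j\le2A$ and $|\alpha|\le n+10$. Expand $\Box w=\p^\alpha(S+2)^jV_Iu_I$ using \eqref{eq:terms}. In each product, single out a factor with the largest number of $S$ derivatives. The other factors have at most $A$ of them, and we regard their product as a coefficient.

By Lemmas~\ref{lem:good} and~\ref{lem:interp}, every term is of one of the kinds (a)--(d), up to a factor $\e_1T^{10\kappa}$ in the coefficient. The quadratic terms give (a) or (b), according to which factor is singled out. The null forms give (d) when the good derivative falls on that factor. Everything else gives (c).

Each of these terms has $L^2$ norm $O(T^{-1/4})$ times the $E$ norm of the factor singled out, by \eqref{eq:sum}. Hence $[w]_I\lesssim\e_1T^{11\kappa}$ when $|\alpha|\le n$, for every $I$. For such $\alpha$, Proposition~\ref{prop:inter} gives
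\begin{equation}\label{eq:increment}
\|\G(\chi_T\Box w)\|_{E_I}\lesssim\e_1^2T^{-1/300}.
\end{equation}
The data and $\chi_0\Box w$ contribute $O(\e)$, by the local theory and \eqref{eq:trace}. Summing over $T$ gives $\|S^ju_I\|_{E_I^n}\lesssim\e+\e_1^2\lesssim\e$.

The same proposition shows that the part of $u_I$ outside its flat cone is much smaller than \eqref{eq:support} suggests.

\begin{lemma}\label{lem:ext}
Where $q_I\ge t^\beta/2$, we have $|\p u_I|_{A+20,n+20}\lesssim\e_1t^{-100}$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Choose a dyadic $T_0\approx t^\beta$, and define
\[
\mathcal Kw=\sum_{T\ge T_0}\G(\chi_TV_Iw).
\]
The function $u_I-\mathcal Ku_I$ is a free wave after time $T_0$, so it is supported in $q\le T_0^{1/2}$ by \eqref{eq:support}. The operator $\mathcal K$ preserves this support condition, and also \eqref{eq:support}. Consequently $u_I=\mathcal K^ku_I$ in $q>T_0^{1/2}$, for every $k$.

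Let $x_k(p)=\|\mathcal K^ku_I\|_{E_I^p}$. Derivatives of $V_Iw$ are sums of terms of the kinds (a), (c) and (d). The part of $[\,\cdot\,]_I$ that involves $\Box\mathcal K^{k-1}u_I$ is controlled by $\mathcal K^{k-2}u_I$. Thus, for $k\ge2$ and $p\le n-10$,
\[
x_k(p)\lesssim T_0^{-1/300}\big(x_{k-1}(p+10)+x_{k-2}(p+10)\big).
\]
By \eqref{B2} and \eqref{eq:increment}, $x_0(n)+x_1(n)\lesssim\e_1$. Hence $x_{2k}(1)\lesssim\e_1T_0^{-k/300}$ whenever $20k+1\le n$. For $N$ large, we obtain
\[
\|\p u_I(t)\|_{L^2(q\ge t^\beta/4)}\lesssim\e_1t^{-M},\qquad M=6(A+\gamma_0+200).
\]
Interpolating with Proposition~\ref{prop:top} on unit balls bounds the derivatives of order at most $4N/5$ by $\e_1t^{-M/6+\gamma_0+1}$. Each $S$ costs one derivative and a factor of $t$.
\end{proof}

\subsection{Closing the pointwise estimates}\label{sec:closing}

Let $w=\p^\alpha S^ju_I$ with $j\le A$ and $|\alpha|\le n$. Write $w=w^0+\sum_T\G(\chi_T\Box w)$. The function $(1-\chi_0)w^0$ is the forward solution for a source of size $\e$ supported in $2\le t\le4$. Proposition~\ref{prop:decay} gives the desired bound for $w^0$. We shall prove that
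\begin{equation}\label{eq:goal}
|g|+\la q\ra|\p g|\lesssim\e_1^2T^{-\delta/40}t^{-1/2}\la q\ra^{-1/2+\delta}
\end{equation}
for $g=\G(\chi_T\Box w)$.

By Lemma~\ref{lem:ext}, the part of the source in $q\ge T^\beta$ is $O(\e_1^2T^{-99})$. Proposition~\ref{prop:decay} with $D=T$ handles it. We may therefore take
\[
g=\G F,\qquad F=\chi_T\,\chi(q/T^\beta)\,\Box w,\qquad D=2T^\beta .
\]
We suppress the factor $\e_1^2T^\beta$, which accounts for all the interpolation losses. By \eqref{eq:terms}, (H2), and Lemmas~\ref{lem:good} and~\ref{lem:interp},
\begin{equation}\label{eq:Fbound}
|F|_{2,2}\lesssim T^{-1}W_I\sum_JW_J+T^{-2}W_I .
\end{equation}

We estimate the integral in \eqref{eq:decay} one circle at a time. Say that $M\ge0$ has \emph{size} $B$ if, on each circle $\{t',r'\text{ constant}\}$, both its integral and its supremum are $O(BT^{-1}W_I)$. The second bound in \eqref{eq:omega} then gives
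\begin{equation}\label{eq:size}
\int\omega M\lesssim BT^{2\beta}\sup_{a}\int\la y\ra^{-3/2+\delta}\big(1+\la y\ra|y-a|^{\beta-1}\big)\,dy\lesssim BT^{2\beta}.
\end{equation}

\emph{Away from the cone.} In $|q'|\le c_0t'$, the right side of \eqref{eq:Fbound} has size $1$, by Lemma~\ref{lem:geo}(4). Elsewhere $W_I\lesssim T^{-3/2+\delta}$. There we use the first bound in \eqref{eq:omega} and
\[
\int_{|x'|\lesssim T}(W_J+T^{-1})|x'-x_*|^{-1}dx'\lesssim\log T,
\]
which gives a contribution $T^{-1/2+\delta}\log T$. Restoring all factors, we have at every point
\[
|g|+\la q\ra|\p g|\lesssim\e_1^2T^{5\beta}t^{-1/2}\la q\ra^{-1/2}.
\]
Since $5\beta=\delta/40$, this proves \eqref{eq:goal} when $\la q\ra\ge T^{1/20}$, and also when $T$ is bounded.

\emph{Near the cone.} Now let $T$ be large, and let $\la q\ra\le T^{1/20}$ at the point $P$. At a point of $J^-(P)$ whose polar angle differs from that of $P$ by $\theta$,
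\[
2rr'(1-\cos\theta)\le(q'-q)(t-t'+r-r').
\]
On the support of $F$, we therefore have $|q'|\lesssim T^{1/20}$, and $J^-(P)$ meets each circle in an arc of length $O(T^{21/40})$. Restricted to $J^-(P)$, the term $T^{-2}W_I$ has size $T^{-19/40}$. The mixed terms of degree three or more have size $T^{-1/2}$.

It remains to treat the quadratic terms. They have the form $b\,\p\phi$, where $\phi=\p^{\alpha'}S^{j'}u_J$, and $b$ is a derivative of $u_I$ multiplied by the cutoffs in $F$. Let $R_1=T^{1/4}$, and split with $\chi(|q_J|/R_1)$. The outer part has size $R_1^{-1/2+\delta}$. On the inner part, Lemma~\ref{lem:geo}(4) gives $\p\phi=c\,t^{-1}\Omega\phi+c\,\bp_J\phi$ within $J^-(P)$. We write this part as $\Omega G+F'$, with
\[
G=c\,t^{-1}\chi(|q_J|/R_1)\,b\,\phi .
\]
Since $t^{-1}\Omega$ is a good derivative for $u_I$, Lemma~\ref{lem:good} shows that, in $J^-(P)$,
\[
|G|_{2,3}\lesssim T^{-2}W_I\mathbf 1_{|q_J|\le2R_1},\qquad|F'|_{2,2}\lesssim T^{-3/2}\mathbf 1_{|q_J|\le2R_1}+T^{-1}W_IW_J\mathbf 1_{|q_J|\ge R_1}.
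\]
Here $W_I\gtrsim T^{-3/40}$. Thus $G$ has size $T^{-3/4}$, and $F'$ has size $T^{-7/40}+R_1^{-1/2+\delta}$.

All terms other than $\Omega G$ now have size at most $T^{-1/9}$. For $\G(\Omega G)=\Omega\G G$, we use the last term on the left of \eqref{eq:decay}, applied to $G$ and $\p G$. This costs a factor $T^{1/2}$, and the weight $\la q\ra$ costs $T^{1/20}$. By \eqref{eq:size},
\[
|g|+\la q\ra|\p g|\lesssim\e_1^2T^{5\beta}\big(T^{-1/9}+T^{-1/5}\big)t^{-1/2}\la q\ra^{-1/2}.
\]
This completes the proof of \eqref{eq:goal}.

Summing over $T$ improves \eqref{B1}, with $C\e$ in place of $\e_1$. The solution is therefore global and decays as stated. Finally, each $\G(\chi_T\Box u_I)$ agrees with a free wave for $t\ge2T$. By \eqref{eq:increment} and \eqref{eq:sum}, its energy norm is $O(\e_1^2T^{-1/300})$ at all times. Let $u_I^+$ be the sum of these free waves and the one which agrees with $u_I-\sum_T\G(\chi_T\Box u_I)$ for $t\ge4$. Only the terms with $T\ge t/2$ contribute to $u_I-u_I^+$ at a time $t\ge4$. This gives the scattering statement and proves Theorem~\ref{thm:main}. \qed

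\begin{thebibliography}{99}

\bibitem{Ali99} S.~Alinhac. Blowup of small data solutions for a quasilinear wave equation in two space dimensions. \emph{Ann. of Math.}, 149:97--127, 1999; Part II, \emph{Acta Math.}, 182:1--23, 1999.

\bibitem{AliI} S.~Alinhac. The null condition for quasilinear wave equations in two space dimensions I. \emph{Invent. Math.}, 145:597--618, 2001.

\bibitem{AliII} S.~Alinhac. The null condition for quasilinear wave equations in two space dimensions II. \emph{Amer. J. Math.}, 123:1071--1101, 2001.

\bibitem{And} J.~Anderson. Global stability for a nonlinear system of anisotropic wave equations. arXiv:2104.11001, 2021.

\bibitem{CLM} Y.~Cai, Z.~Lei, and N.~Masmoudi. Global well-posedness for 2D nonlinear wave equations without compact support. arXiv:1712.02130, 2017.

\bibitem{CK} M.~Christ and A.~Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.}, 179:409--425, 2001.

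\bibitem{Chr} D.~Christodoulou. Global solutions of nonlinear hyperbolic equations for small initial data. \emph{Comm. Pure Appl. Math.}, 39:267--282, 1986.

\bibitem{Hid} K.~Hidano. The global existence theorem for quasi-linear wave equations with multiple speeds, II. arXiv:1310.6523, 2013.

\bibitem{Hor} L.~H\"ormander. \emph{Lectures on nonlinear hyperbolic differential equations}. Springer, Berlin, 1997.

\bibitem{Hos} A.~Hoshiga. The existence of global solutions to systems of quasilinear wave equations with quadratic nonlinearities in 2-dimensional space. \emph{Funkcial. Ekvac.}, 49:357--384, 2006.

\bibitem{HK} A.~Hoshiga and H.~Kubo. Global solvability for systems of nonlinear wave equations with multiple speeds in two space dimensions. \emph{Differential Integral Equations}, 17:593--622, 2004.

\bibitem{Kat} S.~Katayama. Global existence for systems of nonlinear wave equations in two space dimensions, II. \emph{Publ. Res. Inst. Math. Sci.}, 31:645--665, 1995.

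\bibitem{Kato} T.~Kato. Wave operators and similarity for some non-selfadjoint operators. \emph{Math. Ann.}, 162:258--279, 1966.

\bibitem{Kla86} S.~Klainerman. The null condition and global existence to nonlinear wave equations. \emph{Lectures in Appl. Math.}, 23:293--326, 1986.

\bibitem{KS} S.~Klainerman and T.~C. Sideris. On almost global existence for nonrelativistic wave equations in 3D. \emph{Comm. Pure Appl. Math.}, 49:307--321, 1996.

\bibitem{KW} S.~Klainerman and X.~Wang. Decay estimates of wave equations in un-isotropic media. arXiv:2508.12049, 2025.

\bibitem{Lie} O.~Liess. Global existence for the nonlinear equations of crystal optics. \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles}, Exp. No. V, 1989.

\bibitem{Mor} C.~S. Morawetz. Time decay for the nonlinear Klein--Gordon equation. \emph{Proc. Roy. Soc. London Ser. A}, 306:291--296, 1968.

\bibitem{Tat} D.~Tataru. Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation. \emph{Trans. Amer. Math. Soc.}, 353:795--807, 2001.

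\bibitem{Wang} X.~Wang. Global solution of 3D anisotropic wave equations with the same speed in one direction. arXiv:2303.03973, 2023.

\bibitem{Yu} D.~Yu. Global existence for a scalar quasilinear wave equation in two space dimensions beyond the cubic null condition. arXiv:2609.14908, 2026.

\bibitem{Zha} D.~Zha. Global and almost global existence for general quasilinear wave equations in two space dimensions. \emph{J. Math. Pures Appl.}, 123:270--299, 2019.

\end{thebibliography}

\end{document}
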